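\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}^2}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\NCdagger}{\mathcal{NC}^\dagger}
\newcommand{\distdagger}{d^\dagger}
\newcommand{\ssm}{\smallsetminus}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\mcg}{MCG}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Fill}{fill}
\DeclareMathOperator{\Push}{Push}
\DeclareMathOperator{\tl}{tl}
\DeclareMathOperator{\SL}{SL}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\title[Finite orbits of lattices acting on surfaces]{Stable translation lengths and finite orbits\\ of lattices acting on surfaces}
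\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every action of a lattice in a higher rank simple Lie group by homeomorphisms on a closed surface of genus at least two has a finite orbit, and in fact that all its minimal sets are finite. No differentiability and no invariant measure are assumed. We also show that a subgroup of finite index acts trivially outside a disjoint union of open disks and annuli, and we deduce that the \(C^0\) Zimmer conjecture for these surfaces is equivalent to the case of the disk. The main step applies to any finitely generated group of isotopically trivial homeomorphisms: either some element has positive stable translation length on the fine curve graph, or the group acts nontrivially on the line, or it fixes a continuum pointwise.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{fine curve graph} of a closed surface \(S\) is a Gromov hyperbolic graph on which \(\Homeo(S)\) acts by isometries. Bowden, Hensel and Webb \cite{bhw} introduced it to study the algebraic structure of this group, and much is now known about the action of a single homeomorphism (see e.g.\ \cite{bhmmw,gm}). In particular, Fanoni, Hensel and Le Roux \cite{fhl} show that in many cases the stable translation length of a homeomorphism is determined by its mapping classes relative to finite invariant sets. For a \emph{group} of homeomorphisms, it is already a problem to know whether there is any finite invariant set. In this article we use stable translation lengths to produce one.

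The motivation is Zimmer's program (see \cite{fisher}). By a \emph{higher rank lattice} we mean a lattice, uniform or not, in a connected, almost simple, linear Lie group of real rank at least two. Examples are the finite index subgroups of \(\SL_n(\Z)\), for \(n\geq 3\). The \(C^0\) version of Zimmer's conjecture predicts that an action of such a group on a surface of genus at least two has finite image.

On the circle, the corresponding statement was proved by Witte \cite{witte} for lattices of higher \(\Q\)-rank, and in general in two steps. Ghys \cite{ghys} and Burger--Monod \cite{bm} showed that there is a finite orbit, which reduces the problem to the interval, and Deroin and Hurtado \cite{dh} settled the case of the interval. On surfaces the conjecture is known for actions by diffeomorphisms: after work of Farb--Shalen \cite{fs}, Polterovich \cite{polterovich} and Franks--Handel \cite{fh}, it was proved by Brown--Fisher--Hurtado \cite{bfh1,bfh2} and extended to \(C^1\) actions by Brown--Damjanovi\'c--Zhang \cite{bdz}. For homeomorphisms, the results we know of (e.g.\ \cite{bv,ye}) rely on finite subgroups, and so do not apply to torsion-free lattices.

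In what follows, \(S\) is an orientable surface of finite type and \(\Homeo_0(S)\) is the group of its homeomorphisms isotopic to the identity. If a group \(\Gamma\) acts on \(S\), we denote by \(\Fix(\Gamma)\) the set of points fixed by all its elements, and by \(\Gamma_0\) the subgroup of elements acting through \(\Homeo_0(S)\). When \(\Gamma\) is a higher rank lattice, \(\Gamma_0\) has finite index \cite{fm}. A \emph{continuum} is a compact connected set with more than one point.

Our first result is a two-dimensional analogue of the theorem of Ghys and Burger--Monod.

\begin{thm}\label{thm:main}
Let \(\Gamma\) be a higher rank lattice acting by homeomorphisms on a finite type surface \(S\) with \(\chi(S)<0\). Then:
\begin{enumerate}
\item \(\Fix(\Gamma_0)\) contains a continuum, and every component of \(S\ssm\Fix(\Gamma_0)\) is an open disk or an open annulus;
\item every non-empty compact \(\Gamma_0\)-invariant set contains a point of \(\Fix(\Gamma_0)\).
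\end{enumerate}
In particular, if \(S\) is closed of genus \(g\geq 2\), every minimal set of \(\Gamma\) is a finite orbit, with at most \(168(g-1)\) points.
\end{thm}

So higher rank lattices have no minimal, no free and no expansive actions on closed surfaces of genus at least two. To our knowledge, it was not even known that their actions preserve a probability measure. The statement is false for the sphere, on which \(\SL_3(\Z)\) acts minimally.

As in dimension one, we deduce that the conjecture does not depend on the topology of the manifold. Let \(\Homeo(D^2,\partial)\) be the group of homeomorphisms of the closed disk fixing the boundary pointwise.

\begin{cor}\label{cor:disk}
Let \(\Gamma\) be a higher rank lattice and \(S\) a finite type surface with \(\chi(S)<0\). The following are equivalent:
\begin{enumerate}
\item some finite index subgroup of \(\Gamma\) acts on \(S\) with infinite image;
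\item some finite index subgroup of \(\Gamma\) has a nontrivial homomorphism to \(\Homeo(D^2,\partial)\).
\end{enumerate}
\end{cor}

We do not settle the case of the disk, and so we do not prove the full conjecture. That case does not follow directly from \cite{dh}, since \(\Homeo(D^2,\partial)\) is not left-orderable \cite{hyde}. Our method also does not apply to the closed torus.

Theorem \ref{thm:main} comes from a trichotomy which holds for all finitely generated groups. As in \cite{fhl}, \(\tl(f)\) denotes the stable translation length of \(f\) on the nonseparating fine curve graph \(\NCdagger(S)\) (see Section \ref{sec:prelim}).

\begin{thm}\label{thm:trichotomy}
Let \(S\) be a closed orientable surface of genus at least two and \(\Gamma\) a finitely generated subgroup of \(\Homeo_0(S)\). Then at least one of the following holds:
\begin{enumerate}
\item \(\tl(f)>0\) for some \(f\in\Gamma\);
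\item there is a nontrivial homomorphism \(\Gamma\to\Homeo^+(\R)\);
\item \(\Fix(\Gamma)\) contains a continuum.
\end{enumerate}
\end{thm}

For higher rank lattices, the first case is excluded by a theorem of Haettel \cite{haettel} and the second by \cite{dh}.

To prove the trichotomy, we take the orbit of a large ball in the universal cover and fill in its holes. If we get the whole plane, then words of length \(k\) drag some point at least \(k\) times around a filling loop. After a bounded correction they become high powers of a pseudo-Anosov mapping class relative to one point, and this forces the first case. If we never get the whole plane, we have arbitrarily large invariant disks, and their prime ends give one of the other two cases.

These ingredients have a history. Filling in the orbit of an open set goes back to Birkhoff, and is used systematically for single homeomorphisms by Koropecki and Tal \cite{kt}. The comparison of the fine curve graph with curve graphs of punctured surfaces is from \cite{bhw,fhl}, and Guih\'eneuf and Militon \cite{gm} relate filling periodic trajectories to positive translation length. Circles at infinity of invariant domains were used to study group actions on surfaces by Calegari \cite{calegari}, Franks--Handel \cite{fh2} and Mann \cite{mann}.

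\section{Preliminaries}\label{sec:prelim}

Surfaces are connected, orientable and, except for compact subsurfaces, without boundary. A surface has \emph{finite type} if it is the complement of a finite set in a closed surface. We denote by \(\mcg(S)\) the group of isotopy classes of all homeomorphisms of \(S\); they may reverse the orientation and permute the punctures.

Suppose \(S\) has finite type and \(\chi(S)<0\). As \(\pi_1(S)\) has trivial center, each \(f\in\Homeo_0(S)\) has a unique lift \(\tilde f\) to the universal cover \(\HH\) which commutes with all deck transformations. This \emph{canonical lift} is obtained by lifting any isotopy from the identity to \(f\), and \(f\mapsto\tilde f\) is a homomorphism. If \(S\) is closed, \(\tilde f\) moves points a bounded hyperbolic distance. For \(F\subset\Homeo_0(S)\) and \(V\subset\HH\) we write
\[FV:=\bigcup_{f\in F}\tilde f(V).\]

\subsection*{Gromov hyperbolic metric spaces}
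The \emph{stable translation length} of an isometry \(f\) of a metric space \(X\) is \(\tl_X(f):=\lim_{n} d(x,f^n(x))/n\). By the triangle inequality, \(d(x,f^j(x))\geq j\tl_X(f)\) for all \(x\in X\) and \(j\geq 1\). If \(F\) is a set of isometries, \(F^k\) denotes the set of products of \(k\) elements of \(F\). We need the following identity of Oreg\'on-Reyes \cite{oregon} (see also \cite{bf}).

\begin{thm}\label{thm:joint}
Let \(F\) be a finite set of isometries of a Gromov hyperbolic space \(X\), and \(x\in X\). Then
\[\lim_{k\to\infty}\frac1k\max_{f\in F^k}d(x,f(x))=\limsup_{k\to\infty}\frac1k\max_{f\in F^k}\tl_X(f).\]
\end{thm}

\subsection*{(Fine) curve graphs}
Let \(S\) be closed of genus at least two. The vertices of \(\NCdagger(S)\) are the nonseparating simple closed curves in \(S\), and edges join disjoint curves. This graph is connected and Gromov hyperbolic \cite{bhw}, and we denote its distance by \(\distdagger\).

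Fix \(p\in S\) and a lift \(o\in\HH\) of \(p\). Let \(\C(S\ssm p)\) be the usual curve graph of the punctured surface, with distance \(d_p\). If two vertices \(\alpha,\beta\) of \(\NCdagger(S)\) avoid \(p\), the curves of a path between them can be pushed slightly off \(p\), keeping consecutive ones disjoint. Hence
\[\distdagger(\alpha,\beta)\geq d_p([\alpha],[\beta]).\]
This gives the only lower bound for \(\distdagger\) that we will use.

\begin{lemma}\label{lem:push}
There are a nontrivial deck transformation \(T\) and \(\tau>0\) with the following property. If \(h\in\Homeo_0(S)\) satisfies \(\tilde h(o)=T^j(o)\) for some \(j\geq 1\), then \(\distdagger(\alpha,h(\alpha))\geq j\tau\) for every \(\alpha\in\NCdagger(S)\) avoiding \(p\).
\end{lemma}

\begin{proof}
Let \(\gamma\in\pi_1(S,p)\) be a filling loop and \(T\) the corresponding deck transformation. By Kra's theorem \cite{kra}, the point-pushing class \(\Push(\gamma)\in\mcg(S\ssm p)\) is pseudo-Anosov. By Masur and Minsky \cite{mm}, its stable translation length \(\tau\) on \(\C(S\ssm p)\) is positive. A homeomorphism \(h\) as in the statement fixes \(p\), and the trajectory of \(p\) under an isotopy from the identity to \(h\) represents \(\gamma^j\). So the class of \(h\) in \(\mcg(S\ssm p)\) is \(\Push(\gamma)^j\), and
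\(\distdagger(\alpha,h(\alpha))\geq d_p([\alpha],\Push(\gamma)^j[\alpha])\geq j\tau\).
\end{proof}

\subsection*{Filled sets and prime ends}
For an open set \(V\subset\HH\), let \(\Fill(V)\) be the complement of the union of all closed, connected, noncompact subsets of \(\HH\) which are disjoint from \(V\). The following properties are standard.

\begin{lemma}\label{lem:fill}
Let \(V\subset\HH\) be open.
\begin{enumerate}
\item \(\Fill(V)\) is the union of the open disks bounded by simple closed curves in \(V\). In particular it is open.
\item A closed, connected, noncompact set which meets \(\Fill(V)\) meets \(V\).
\item Filling preserves inclusions and commutes with homeomorphisms of \(\HH\), and \(V\subset\Fill(V)=\Fill(\Fill(V))\).
\item If \(V\) is non-empty and connected, \(\Fill(V)\) is an open topological disk.
\end{enumerate}
\end{lemma}

\begin{proof}
A closed, connected, noncompact set meeting the disk bounded by a simple closed curve also meets the curve. This gives one inclusion in (1). For the other, it is enough to consider \(x\in\Fill(V)\ssm V\). The component of \(x\) in the closed set \(\HH\ssm V\) is compact, so it lies in a compact set \(A\) which is open in \(\HH\ssm V\). Take a neighborhood of \(A\) which is a finite union of disjoint compact subsurfaces and misses the rest of \(\HH\ssm V\). Its boundary lies in \(V\), and one of its boundary curves surrounds \(x\).

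Items (2) and (3) follow from the definition. For (4), each disk in (1) meets \(V\), so \(\Fill(V)\) is connected. By (1) and (3), every simple closed curve in \(\Fill(V)\) bounds a disk in \(\Fill(V)\).
\end{proof}

We will use Carath\'eodory's theory of prime ends (see \cite{mather}). Let \(U\) be an open disk in the sphere whose complement has more than one point, so that its frontier \(\partial U\) is a continuum. Adding the \emph{circle of prime ends} compactifies \(U\) to a closed disk, and every homeomorphism of the sphere preserving \(U\) induces a homeomorphism of this closed disk. Its action on the circle depends only on its restriction to the complement of a compact subset of \(U\). An arc in \(U\) landing at a point \(z\in\partial U\) converges to a prime end, and this prime end determines \(z\). As such points \(z\) are dense in \(\partial U\), we get:

\begin{lemma}\label{lem:prime}
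A homeomorphism of the sphere which preserves \(U\) and fixes every prime end of \(U\) fixes \(\partial U\) pointwise.
\end{lemma}

Similarly, an open disk or annulus in a closed surface has a natural compactification: each end which converges to a single point of the surface is filled with that point, and every other end is given a circle of prime ends \cite{mather}.

\subsection*{Ends}
Let \(W\) be a connected open subset of a closed surface. Since \(W\) has finite genus, its end compactification \(W^*\) is a closed surface, and the set of ends \(W^*\ssm W\) is compact and totally disconnected \cite{richards}. Homeomorphisms of \(W\) extend to \(W^*\).

\begin{lemma}\label{lem:ends}
Let \(f\) be an orientation-preserving homeomorphism of \(W\) which preserves every free homotopy class of oriented loops. Then \(f\) fixes every end of \(W\). Moreover, if \(Q\) is a finite set of ends with \(\chi(W^*\ssm Q)<0\), then \(f\in\Homeo_0(W^*\ssm Q)\).
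\end{lemma}

\begin{proof}
Suppose \(f(e)\neq e\) for an end \(e\). Choose a closed disk \(D\subset W^*\), with \(\partial D\subset W\), containing \(e\) but not \(f(e)\). The algebraic intersection number of \(\partial D\) with a proper line in \(W\) joining two ends \(e_1\) and \(e_2\) is \(\mathbf 1_D(e_2)-\mathbf 1_D(e_1)\). As \(\partial D\) and \(\partial f(D)\) are homotopic in \(W\), the function \(\mathbf 1_D-\mathbf 1_{f(D)}\) is constant on the set of ends. But it is nonnegative at \(e\) and negative at \(f(e)\), a contradiction.

Every loop in \(W^*\ssm Q\) can be homotoped into \(W\), so \(f\) preserves every conjugacy class in \(\pi_1(W^*\ssm Q)\). An automorphism of a free group or of a closed orientable surface group with this property is inner \cite{grossman}. So \(f\) is homotopic, and hence isotopic, to the identity of \(W^*\ssm Q\).
\end{proof}

\subsection*{Higher rank lattices}
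A higher rank lattice is finitely generated, and its finite index subgroups are higher rank lattices. Apart from this, the proofs of our main results use only the following facts.

\begin{thm}\label{thm:lattices}
Let \(\Gamma\) be a higher rank lattice.
\begin{enumerate}
\item \textup{(Haettel \cite{haettel}, see also \cite{bcfs})} In every isometric action of \(\Gamma\) on a Gromov hyperbolic space, all elements have zero stable translation length.
\item \textup{(Ghys \cite{ghys}, Deroin--Hurtado \cite{dh})} Every action of \(\Gamma\) by homeomorphisms on the circle has finite image. In particular, every homomorphism \(\Gamma\to\Homeo^+(\R)\) is trivial.
\item \textup{(Farb--Masur \cite{fm}, see also \cite{haettel})} Every homomorphism from \(\Gamma\) to the mapping class group of a finite type surface has finite image.
\end{enumerate}
\end{thm}

\section{Proving the trichotomy}\label{sec:trichotomy}

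In this section we prove Theorem \ref{thm:trichotomy}. The surface \(S\) is closed of genus at least two, and \(p\), \(o\), \(T\) and \(\tau\) are as in Lemma \ref{lem:push}. We fix \(\alpha\in\NCdagger(S)\) avoiding \(p\). By a \emph{ball} we mean an open ball of \(\HH\) centered at \(o\).

The first observation is that moving a point by a bounded amount has a bounded cost in the fine curve graph.

\begin{lemma}\label{lem:correction}
For every ball \(B\) there is \(C>0\) such that for every \(x\in B\) there is \(u_x\in\Homeo_0(S)\) with \(\tilde u_x(o)=x\) and \(\distdagger(\alpha,u_x(\alpha))\leq C\).
\end{lemma}

\begin{proof}
Cover \(S\) by the interiors \(D_1,\dots,D_m\) of finitely many embedded closed disks, and choose \(\beta_i\in\NCdagger(S)\) disjoint from \(D_i\). A homeomorphism supported in \(D_i\) fixes \(\beta_i\), so it moves \(\alpha\) by at most \(C_0:=2\max_i\distdagger(\alpha,\beta_i)\). Its canonical lift preserves each lift of \(D_i\).

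There is \(N\), depending only on the radius of \(B\) and on a Lebesgue number of the cover, such that the projection to \(S\) of the geodesic segment \([o,x]\) is a concatenation of at most \(N\) paths, each contained in some \(D_i\). For each of these paths, choose a homeomorphism supported in the corresponding disk and sending the initial point to the final point. Their composition \(u_x\) satisfies \(\tilde u_x(o)=x\) and moves \(\alpha\) by at most \(C:=NC_0\).
\end{proof}

The next proposition is the key step. It turns a purely qualitative assumption into a linear estimate.

\begin{prop}\label{prop:spread}
Let \(\Gamma\) be a subgroup of \(\Homeo_0(S)\). If \(\Fill(\Gamma B)=\HH\) for some ball \(B\), then \(\tl(f)>0\) for some \(f\in\Gamma\).
\end{prop}

\begin{proof}
Enlarging \(B\), we can assume that it contains the segment \(I:=[o,T(o)]\). By Lemma \ref{lem:fill}(1) and the compactness of curves, \(\HH=\Fill(\Gamma B)\) is the directed union of the open sets \(\Fill(FB)\), where \(F\) ranges over the finite subsets of \(\Gamma\). Since \(T(B)\) is relatively compact, there is a finite set \(F\subset\Gamma\) such that
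\[T(B)\subset\Fill(FB).\]

We claim that for every \(k\geq 1\)
\begin{equation}\label{eq:spread}
T^k(B)\subset\Fill(F^kB).
\end{equation}
Indeed, suppose this holds for \(k\). For \(f\in F\), the lift \(\tilde f\) commutes with \(T\), so
\[T^k(\tilde f(B))=\tilde f(T^k(B))\subset\tilde f(\Fill(F^kB))\subset\Fill(F^{k+1}B).\]
Thus \(T^k(FB)\subset\Fill(F^{k+1}B)\), and by Lemma \ref{lem:fill}(3)
\[T^{k+1}(B)\subset T^k(\Fill(FB))=\Fill(T^k(FB))\subset\Fill(F^{k+1}B).\]

Now fix \(k\) and consider the set \(\bigcup_{j\geq k}T^j(I)\). It is closed, connected and noncompact, and it meets \(\Fill(F^kB)\) by \eqref{eq:spread}. By Lemma \ref{lem:fill}(2) it meets \(F^kB\). So there are \(f\in F^k\), points \(x,y\in B\) and an integer \(j\geq k\) such that
\[\tilde f(x)=T^j(y).\]
Let \(C\), \(u_x\) and \(u_y\) be given by Lemma \ref{lem:correction}, and set \(h:=u_y^{-1}fu_x\). Then
\[\tilde h(o)=\tilde u_y^{-1}(T^j(y))=T^j(o).\]
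By Lemma \ref{lem:push} and the triangle inequality,
\[\distdagger(\alpha,f(\alpha))\geq\distdagger(\alpha,h(\alpha))-2C\geq k\tau-2C.\]
The constant \(C\) does not depend on \(k\), so
\[\lim_{k\to\infty}\frac1k\max_{f\in F^k}\distdagger(\alpha,f(\alpha))\geq\tau>0.\]
As \(\NCdagger(S)\) is Gromov hyperbolic, Theorem \ref{thm:joint} gives an element of some \(F^k\) with positive stable translation length.
\end{proof}

When all stable translation lengths vanish, the proposition provides arbitrarily large invariant disks, and hence actions on circles of prime ends. To get an action on the line, we will show that each relation of the group lifts once the disk is large enough.

\begin{proof}[Proof of Theorem \ref{thm:trichotomy}]
Assume that \(\tl(f)=0\) for every \(f\in\Gamma\) and that \(\Fix(\Gamma)\) contains no continuum. We will construct a nontrivial action of \(\Gamma\) on the line.

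\emph{Invariant disks.} Let \(s_1,\dots,s_r\) generate \(\Gamma\). For each \(i\), choose a compactly supported homeomorphism \(\kappa_i\) of \(\HH\) such that \(\sigma_i:=\tilde s_i\kappa_i\) fixes \(o\). Let \(B_1\subset B_2\subset\cdots\) be balls exhausting \(\HH\), with \(B_1\) containing the points \(\tilde s_i(o)\) and the supports of the \(\kappa_i\). Since \(\tilde s_i(B_n)\) meets \(B_n\) for every \(i\), the open set \(\Gamma B_n\) is connected. So
\[U_n:=\Fill(\Gamma B_n)\]
is an open disk, invariant under the canonical lifts of the elements of \(\Gamma\). By Proposition \ref{prop:spread}, \(U_n\neq\HH\). Viewing \(U_n\) in the sphere \(\HH\cup\{\infty\}\), we get an orientation-preserving action of \(\Gamma\) on its circle of prime ends.

This action is nontrivial. Otherwise, by Lemma \ref{lem:prime}, the canonical lifts would fix the continuum \(\partial U_n\) pointwise. It contains a continuum avoiding \(\infty\), whose projection to \(S\) would be a continuum in \(\Fix(\Gamma)\).

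\emph{Lifting to lines.} Let \(\FF\) be the free group on \(s_1,\dots,s_r\), and \(R\) the kernel of \(\FF\to\Gamma\). Sending \(s_i\) to \(\sigma_i\) defines an action \(w\mapsto\sigma_w\) of \(\FF\) on \(\HH\) which fixes \(o\) and preserves each \(U_n\). Outside a compact subset of \(U_1\), the map \(\sigma_w\) agrees with the canonical lift of the image of \(w\) in \(\Gamma\). In particular, the two maps act in the same way on the prime ends of \(U_n\).

Let \(A:=\HH\ssm\{o\}\), let \(\hat A\) be its universal cover, and let \(\theta:\hat A\to\R\) be the polar angle around \(o\). Each \(\sigma_w\) moves points a bounded distance, so the angle between \(x\) and \(\sigma_w(x)\), seen from \(o\), tends to zero as \(x\) goes to infinity. Hence \(\sigma_w\) has a unique lift \(\hat\sigma_w\) to \(\hat A\) such that
\begin{equation}\label{eq:angle}
\theta\circ\hat\sigma_w-\theta\longrightarrow 0\quad\text{uniformly as the distance to \(o\) tends to infinity.}
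\end{equation}
Condition \eqref{eq:angle} is stable under composition, so \(w\mapsto\hat\sigma_w\) is an action of \(\FF\).

The inclusion \(U_n\ssm\{o\}\hookrightarrow A\) is a homotopy equivalence, so the preimage \(\hat U_n\subset\hat A\) of \(U_n\ssm\{o\}\) is its universal cover. Adding the prime ends to \(U_n\ssm\{o\}\) gives a half-open annulus. Its universal cover is the union of \(\hat U_n\) and a boundary line \(L_n\), which covers the circle of prime ends. Each \(\hat\sigma_w|_{\hat U_n}\) lifts the restriction of a homeomorphism of this half-open annulus, so it extends continuously to \(L_n\). We obtain an orientation-preserving action of \(\FF\) on \(L_n\), with the following properties.
\begin{itemize}
\item It is nontrivial, since it lifts the action on the prime ends of \(U_n\).
\item Every \(w\in R\) acts trivially on \(L_n\) for all large \(n\). Indeed, \(\sigma_w\) is the identity outside some closed ball \(K\). On the connected preimage of \(\HH\ssm K\), the lift \(\hat\sigma_w\) agrees with a deck transformation, which is trivial by \eqref{eq:angle}. As soon as \(K\subset B_n\), this shows that \(\hat\sigma_w\) is the identity near \(L_n\).
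\end{itemize}

\emph{Passing to the limit.} For each \(n\), choose \(t_n\in L_n\) which is moved by one of the generators, and fix a nonprincipal ultrafilter \(\omega\) on the positive integers. For \(v,w\in\FF\), write \(v\preceq w\) if \(v\cdot t_n\leq w\cdot t_n\) for \(\omega\)-almost every \(n\). This is a left-invariant total preorder. Identifying \(v\) and \(w\) when \(v\preceq w\preceq v\), we get a countable totally ordered set \(\Omega\), on which \(\FF\) acts preserving the order.

By the second property above, \(R\) acts trivially on \(\Omega\), so this is an action of \(\Gamma\). As there are finitely many generators, one of them moves \(t_n\) for \(\omega\)-almost every \(n\), so the action is nontrivial. Finally, \(\Omega\times\Q\) with the lexicographic order is isomorphic to \(\Q\). Letting \(\Gamma\) act on the first factor and passing to the completion gives a nontrivial homomorphism \(\Gamma\to\Homeo^+(\R)\).
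\end{proof}

\section{Fixed points of higher rank lattices}\label{sec:lattices}

In this section we prove Theorem \ref{thm:main} and Corollary \ref{cor:disk}. The first part of Theorem \ref{thm:main} depends on only two properties of a group \(\Gamma\):
\begin{itemize}
\item[(a)] in every isometric action of \(\Gamma\) on a Gromov hyperbolic space, all elements have zero stable translation length;
\item[(b)] every homomorphism \(\Gamma\to\Homeo^+(\R)\) is trivial.
\end{itemize}
Both properties pass to quotients. We will show:

\begin{thm}\label{thm:structure}
Let \(\Gamma\) be a finitely generated group satisfying \textup{(a)} and \textup{(b)}. Suppose it acts on a finite type surface \(S\) with \(\chi(S)<0\) by homeomorphisms isotopic to the identity. Then \(\Fix(\Gamma)\) contains a continuum, and every component of \(S\ssm\Fix(\Gamma)\) is an open disk or an open annulus.
\end{thm}

We first find the continuum, by passing to a branched cover.

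\begin{lemma}\label{lem:continuum}
Under the assumptions of Theorem \ref{thm:structure}, \(\Fix(\Gamma)\) contains a continuum.
\end{lemma}

\begin{proof}
Let \(b\geq 0\) be the number of punctures of \(S\), and choose \(m\geq1\) with \(\chi(S)+b/m<0\). As \(\pi_1(S)\) is residually finite, there is a finite cover \(\Sigma\to S\), of some degree \(d\), with local degree at least \(m\) at every puncture. Then \(\Sigma\) has at most \(db/m\) punctures, so
\[\chi(\Sigma^*)\leq d\,(\chi(S)+b/m)<0,\]
and the closed surface \(\Sigma^*\) has genus at least two.

The canonical lifts define an action of \(\Gamma\) on \(\Sigma\) by homeomorphisms isotopic to the identity, and so a homomorphism \(\Gamma\to\Homeo_0(\Sigma^*)\). Apply Theorem \ref{thm:trichotomy} to its image. The first two cases are excluded by (a) and (b), so \(\Gamma\) fixes a continuum of \(\Sigma^*\) pointwise. It contains a continuum avoiding the punctures, which projects to a continuum in \(\Fix(\Gamma)\subset S\).
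\end{proof}

We want to apply this lemma again inside each component of the complement of the fixed set. For this we need to know that the action on such a component is homotopically trivial.

\begin{lemma}\label{lem:loops}
Under the assumptions of Theorem \ref{thm:structure}, let \(W\) be a component of \(S\ssm\Fix(\Gamma)\). Then every \(f\in\Gamma\) preserves \(W\) and every free homotopy class of oriented loops in \(W\).
\end{lemma}

\begin{proof}
If \(f(W)\neq W\), then \(f\) has no fixed point in \(W\). As it fixes the frontier of \(W\), the set \(W\) is then a component of \(S\ssm\Fix(f)\). This contradicts the theorem of Brown and Kister \cite{bk}, by which an orientation-preserving homeomorphism of a connected manifold preserves every component of the complement of its fixed set. So \(f(W)=W\).

Next we claim that for every finite set \(P\subset\Fix(\Gamma)\), the homomorphism \(\Gamma\to\mcg(S\ssm P)\) is trivial. This holds by assumption if \(P=\emptyset\). If it holds for \(P\), and \(q\in\Fix(\Gamma)\ssm P\), then by the Birman exact sequence \cite{primer} the image of \(\Gamma\) in \(\mcg(S\ssm(P\cup\{q\}))\) lies in a copy of \(\pi_1(S\ssm P)\). This is a free group or a closed orientable surface group, so it embeds in \(\Homeo^+(\R)\). By (b) the image is trivial, and the claim follows by induction.

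Let \(c\) be a loop in \(W\). Choose a compact connected subsurface \(Y\subset W\) containing \(c\) and \(f(c)\). Add to \(Y\) the components of \(S\ssm Y\) which contain neither a puncture nor a point of \(\Fix(\Gamma)\); these are contained in \(W\). Let \(P\) consist of one point of \(\Fix(\Gamma)\) in each remaining component that contains such a point. Then no complementary piece of \(Y\) in \(S\ssm P\) is a disk or a compact annulus, so two loops in \(Y\) which are freely homotopic in \(S\ssm P\) are freely homotopic in \(Y\). By the claim, this applies to \(c\) and \(f(c)\).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:structure}]
The first assertion is Lemma \ref{lem:continuum}. Let \(W\) be a component of \(S\ssm\Fix(\Gamma)\). Since \(\Fix(\Gamma)\neq\emptyset\), it has at least one end. Suppose it is neither a disk nor an annulus. Then it has positive genus or at least three ends, so there is a finite set \(Q\) of ends with \(\chi(W^*\ssm Q)<0\).

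By Lemmas \ref{lem:loops} and \ref{lem:ends}, \(\Gamma\) acts on the finite type surface \(W^*\ssm Q\) by homeomorphisms isotopic to the identity. By Lemma \ref{lem:continuum}, it fixes a continuum of this surface pointwise. The set \(W^*\ssm W\) is totally disconnected, so the continuum meets \(W\). This is a contradiction, as \(W\) is disjoint from \(\Fix(\Gamma)\).
\end{proof}

For the second part of Theorem \ref{thm:main}, we have to rule out compact invariant sets inside the complementary disks and annuli. The circle action in the next proof is due to Calegari \cite{calegari}; see also \cite{bw}.

\begin{lemma}\label{lem:plane}
Suppose a higher rank lattice \(\Lambda\) acts on the sphere \(S^2\), preserving the orientation and fixing a point \(e\). Then every non-empty compact invariant set \(K\) with \(e\notin K\) contains a finite orbit.
\end{lemma}

\begin{proof}
Let \(V\) be the component of \(S^2\ssm K\) containing \(e\). It is invariant, and its ends correspond to the components of \(S^2\ssm V\). The frontier of each such component lies in \(K\), and its complement is an open disk.

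We claim that a finite index subgroup of \(\Lambda\) preserves one of these components. This is clear if there is only one. Otherwise \(V\ssm\{e\}\) has at least three ends. Give it a complete hyperbolic metric of the first kind, for which \(e\) is a cusp. Lifts of homeomorphisms of \(V\ssm\{e\}\) then extend to \(\partial\HH\). Let \(\xi\in\partial\HH\) be a lift of the cusp and let \(t\) generate its stabilizer in the deck group. Every element of \(\Lambda\) has a lift fixing \(\xi\), which commutes with \(t\) and is unique up to a power of \(t\). So \(\Lambda\) acts on the circle \((\partial\HH\ssm\{\xi\})/\langle t\rangle\), and by Theorem \ref{thm:lattices}(2) the kernel has finite index. An element of the kernel has a lift which is the identity on \(\partial\HH\), and which therefore commutes with the deck group. Such an element preserves all free homotopy classes in \(V\ssm\{e\}\), so it fixes all ends by Lemma \ref{lem:ends}. This proves the claim.

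Let \(X\) be a component given by the claim. If \(X\) is a point, it lies in \(K\) and has a finite orbit. Otherwise, by Theorem \ref{thm:lattices}(2), a finite index subgroup fixes all prime ends of the disk \(S^2\ssm X\). By Lemma \ref{lem:prime}, it fixes \(\partial X\subset K\) pointwise.
\end{proof}

\begin{lemma}\label{lem:finite-orbits}
Under the assumptions of Theorem \ref{thm:main}, every finite orbit of \(\Gamma_0\) is a single point.
\end{lemma}

\begin{proof}
Let \(O\) be a finite orbit. By Theorem \ref{thm:lattices}(3), \(\Gamma_0\) has finite index in \(\Gamma\), and its image in \(\mcg(S\ssm O)\) is finite. This image lies in the kernel of the map forgetting \(O\), which is the braid group of \(S\) on \(|O|\) strands \cite{primer}. The braid group is the fundamental group of a finite-dimensional aspherical manifold, so it is torsion-free. Hence the image is trivial, and \(\Gamma_0\) fixes each point of \(O\).
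\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\((1)\) By Theorem \ref{thm:lattices}(3), \(\Gamma_0\) has finite index in \(\Gamma\), so it is a higher rank lattice. It satisfies (a) and (b) by Theorem \ref{thm:lattices}(1) and (2), and we can apply Theorem \ref{thm:structure}.

\((2)\) Suppose \(K\) is a non-empty compact \(\Gamma_0\)-invariant set disjoint from \(\Fix(\Gamma_0)\), and let \(W\) be a component of \(S\ssm\Fix(\Gamma_0)\) meeting \(K\). The frontier of \(W\) is disjoint from \(K\), so \(K\cap W\) is compact. By \((1)\), \(W^*\) is a sphere. By Lemmas \ref{lem:loops} and \ref{lem:ends}, \(\Gamma_0\) acts on it, preserving \(K\cap W\) and fixing an end of \(W\). Lemma \ref{lem:plane} gives a finite orbit in \(K\cap W\). By Lemma \ref{lem:finite-orbits} this is a point of \(\Fix(\Gamma_0)\), a contradiction.

Finally, let \(S\) be closed of genus \(g\geq2\). By \((2)\), every minimal set of \(\Gamma\) is the orbit of a point of \(\Fix(\Gamma_0)\), so it has at most \([\Gamma:\Gamma_0]\) points. The quotient \(\Gamma/\Gamma_0\) is a finite subgroup of \(\mcg(S)\). By Nielsen realization and Hurwitz's bound \cite{primer}, its orientation-preserving subgroup has order at most \(84(g-1)\).
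\end{proof}

\begin{rmk}
For closed nonorientable surfaces of negative Euler characteristic, one gets finiteness of all minimal sets by lifting the action to the orientation double cover.
\end{rmk}

It remains to prove the reduction to the disk.

\begin{proof}[Proof of Corollary \ref{cor:disk}]
Assume (2). The group \(\Homeo(D^2,\partial)\) is torsion-free, so the homomorphism has infinite image. Embedding the disk in \(S\) and extending by the identity gives (1).

Assume (1). Replacing \(\Gamma\) by a finite index subgroup, we can suppose that \(\Gamma\) itself acts with infinite image. Then \(\Gamma_0\) acts nontrivially, so \(S\ssm\Fix(\Gamma_0)\) has a component \(W\). It is a \(\Gamma_0\)-invariant disk or annulus, by Theorem \ref{thm:main} and Lemma \ref{lem:loops}.

View \(W\) inside the closed surface \(S^*\). If every end of \(W\) converged to a single point, \(S^*\) would be a sphere and \(S\) would have at most two punctures, contradicting \(\chi(S)<0\). So the prime end compactification of \(W\) is a closed disk or a closed annulus, on which \(\Gamma_0\) acts. By Theorem \ref{thm:lattices}(2), a finite index subgroup \(\Gamma_1\) of \(\Gamma_0\) fixes its boundary pointwise. By Lemma \ref{lem:finite-orbits}, \(\Gamma_0\) has no finite orbit in \(W\), so \(\Gamma_1\) acts nontrivially on \(W\). In the case of an annulus, glue a disk to one boundary component and extend by the identity. In both cases we get a nontrivial homomorphism \(\Gamma_1\to\Homeo(D^2,\partial)\).
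\end{proof}

\end{document}
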